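\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumitem,a4wide,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Qu}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}

\title[Ergodic theorems and Connes embeddability]{Individual ergodic theorems on noncommutative $L_p$-spaces and Connes embeddability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we show that Connes embeddability is equivalent to a pointwise ergodic theorem. We construct one increasing sequence of integers $(n_j)$ with two properties. On every Connes embeddable semifinite von Neumann algebra, the averages $N^{-1}\sum_{j\le N}T^{n_j}$ satisfy the maximal and individual ergodic theorems for every $1<p<\infty$ and every positive contraction $T$ of $L_p$. Over every $\mathrm{II}_1$ factor which is not Connes embeddable, the same averages of the Bernoulli shift diverge on a projection and satisfy no maximal inequality. Together with $\mathrm{MIP}^*=\mathrm{RE}$, this gives a maximal inequality on $\Z$ which holds for matrix-valued functions of all sizes and all $1<p<\infty$, but fails for every finite $p$ with coefficients in some $\mathrm{II}_1$ factor. The proof encodes non-embeddability in finitely many exact relations between projections, turns these into a maximal inequality on a finite set, and realizes that inequality on the integers by means of prime divisors.
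\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Akcoglu's theorem \cite{Ak} states that the Ces\`aro averages of a positive contraction of a classical $L_p$-space, $1<p<\infty$, satisfy a maximal inequality and converge almost everywhere. Its proof by dilation gives more. Combined with Calder\'on's transference principle \cite{Ca}, it carries maximal inequalities for averages of the shift on $\ell_p(\Z)$ over to all positive contractions. Jones, Olsen and Wierdl \cite{JOW} extended subsequence ergodic theorems to positive contractions in this way. Whether such an inequality holds is thus a property of the subsequence, and the measure space plays no part.

The noncommutative theory began with Lance \cite{La} and Yeadon \cite{Ye}, and Junge and Xu \cite{JX} proved the maximal ergodic theorem for Dunford--Schwartz operators. Akcoglu's dilation is not available here \cite{JL}. Hong, Ray and Wang \cite{HRW} nevertheless obtained the maximal inequality for the closed convex hull of the positive Lamperti contractions, and asked for it for all positive contractions. Ghorui, Hong and Ray \cite{GHR} have recently answered their question. Meanwhile the theory has reached polynomial, prime and random subsequences \cite{HLRW,HW,LZ}.

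Noncommutative transference \cite{HLW,HRW} reduces an automorphism of $\M$ to the shift on $\ell_p(\Z;L_p(\M))$, so the algebra survives as a space of coefficients. In the results above it makes no difference which algebra this is. For instance, the completely bounded Akcoglu theorem of \cite[Section 5]{HRW} holds with coefficients in any semifinite algebra. By contrast, the polynomial estimates of \cite[Section 4]{HRW} are proved under the assumption QWEP, which for tracial algebras is equivalent to Connes embeddability \cite{Ki}. It is natural to ask whether an ergodic theorem can ever require such an assumption.

\begin{Qu}\label{qu}
Suppose that the ergodic theorem along a sequence of integers holds on all von Neumann algebras that can be approximated by matrices. Does it hold on every tracial von Neumann algebra?
\end{Qu}

Non-embeddable factors exist, by the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of Ji, Natarajan, Vidick, Wright and Yuen \cite{MIP}. This alone does not settle the question. Non-embeddability gives a small discrepancy in finitely many moments. To break an ergodic theorem one needs an unbounded discrepancy, for positive and translation invariant averages.

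We show that the answer is negative, and that one sequence detects every non-embeddable factor. Given integers $n_1<n_2<\cdots$ and an operator $T$, put
\[
B_N(T)=\frac1N\sum_{j=1}^N T^{n_j}.
\]
The \emph{Bernoulli shift} over a $\mathrm{II}_1$ factor $\N$ is the shift automorphism $\sigma$ of the $\mathrm{II}_1$ factor $\N^{\otimes\Z}$. We abbreviate ``Connes embeddable'' to \emph{embeddable} and ``bilaterally almost uniformly'' to b.a.u. The definitions are recalled in Section \ref{sec:pre}.

\begin{thm}\label{main}
There is a strictly increasing sequence $(n_j)$ of positive integers with the following properties.
\begin{enumerate}[label=\emph{(\roman*)}]
\item Let $\M$ be an embeddable semifinite von Neumann algebra, let $1<p<\infty$, and let $T$ be a positive contraction of $L_p(\M)$. Then for all $x\in L_p(\M)$,
\begin{equation}\label{eq:max}
\big\|(B_N(T)x)_{N\ge1}\big\|_{L_p(\M;\ell_\infty)}\le C'_p\|x\|_p ,
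\end{equation}
where $C'_p$ depends only on $p$. Moreover $B_N(T)x$ converges b.a.u.\ to the mean ergodic limit of $x$.
\item Let $\N$ be a $\mathrm{II}_1$ factor which is not embeddable, and let $\sigma$ be its Bernoulli shift. For every $0<\eps<1$ there is a projection $f\in\N^{\otimes\Z}$ with $\tau(f)<\eps$ such that
\begin{equation}\label{eq:sweep}
\limsup_{N\to\infty}\|e\,B_N(\sigma)(f)\,e\|_\infty\ge\tau(e)\qquad\text{for every projection } e\in \N^{\otimes\Z}.
\end{equation}
The sequence $B_N(\sigma)f$ does not converge b.a.u., and $\sigma$ does not satisfy \eqref{eq:max} for any $p<\infty$ and any constant.
\end{enumerate}
\end{thm}

Part (i) covers all classical measure spaces, the Schatten classes, the hyperfinite factors of type II and the free group factors. Property \eqref{eq:sweep} is a noncommutative form of strong sweeping out \cite{ABJ}, the most severe failure of pointwise convergence. Since $\N^{\otimes\Z}$ is embeddable whenever $\N$ is, we obtain the following characterization.

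\begin{cor}\label{cor:char}
For a $\mathrm{II}_1$ factor $\N$ with Bernoulli shift $\sigma$, the following are equivalent:
\begin{enumerate}[label=\emph{(\roman*)}]
\item $\N$ is embeddable;
\item for all $1<p<\infty$, all positive contractions of $L_p(\N^{\otimes\Z})$ satisfy the maximal and individual ergodic theorems along $(n_j)$;
\item $B_N(\sigma)f$ converges b.a.u.\ for every projection $f$;
\item $\sigma$ satisfies a maximal inequality along $(n_j)$ for some $p<\infty$.
\end{enumerate}
\end{cor}

Neither statement uses $\mathrm{MIP}^*=\mathrm{RE}$. That theorem shows that case (ii) of Theorem \ref{main} occurs, and so answers Question \ref{qu}. It also shows that a completely bounded maximal inequality need not extend to general coefficients.

\begin{cor}\label{cor:cb}
The averages $F\mapsto\frac1N\sum_{j\le N}F(\cdot+n_j)$ satisfy the maximal inequality on $\ell_p(\Z;S_p^d)$ for every $1<p<\infty$, with a constant independent of $d$. There is a $\mathrm{II}_1$ factor $\mathcal Q$ such that they fail it on $\ell_p(\Z;L_p(\mathcal Q))$ for every $p<\infty$.
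\end{cor}

To our knowledge, no maximal inequality or individual ergodic theorem was previously known to distinguish the hyperfinite $\mathrm{II}_1$ factor from another one. The proof has three main steps.

\begin{enumerate}[label=(\roman*)]
\item \emph{Exact relations} (Theorem \ref{thm:encode}). For each non-embeddable factor $\N$ we find finitely many relations between commuting projections which can be solved exactly in $\N\bar\otimes\N$, and in no embeddable algebra. We start from Kirchberg's moment criterion \cite{Ki} and use the Mermin--Peres square \cite{Me,Pe} to express inequalities between moments by such relations. Exactness is what later gives divergence on a bounded element together with convergence for all $p>1$.

\item \emph{A finite maximal inequality} (Proposition \ref{prop:scheme}). Such a system defines a maximal operator on a finite set. Its norm is $1$ on an algebra which contains a solution, while its $L_2$-norm is uniformly less than $1$ on embeddable algebras. Products make the gap arbitrarily large. The ideas here come from nonlocal games. The maximal norm is a form of the multiplicative relaxation of Dinur and Steurer \cite{DS} and Dinur, Steurer and Vidick \cite{DSV}, and the gap comes from Connes' distribution lemma \cite{Co}, as in \cite{Vi,MS,Cu}.

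\item \emph{Realization on the integers} (Propositions \ref{prop:arith} and \ref{prop:block}). This is the main analytic step. When finite kernels are turned into convolution kernels, every translate of every kernel becomes available at every point, which in general destroys the estimate. We represent each point of the finite set by the multiples of a large set of primes. Independence of residues and a noncommutative collision estimate (Lemma \ref{lem:hash}) then show that different translates hardly interact. The resulting sets are concatenated in long blocks, as is usual in the classical theory (compare \cite{Be}).
\end{enumerate}

Section \ref{sec:pre} contains background. Sections \ref{sec:sys}, \ref{sec:scheme} and \ref{sec:int} carry out the three steps. In Section \ref{sec:erg} we construct the sequence and prove the results above.

\section{Preliminaries}\label{sec:pre}

\subsection{Noncommutative maximal norms}
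Throughout, $\M$ carries a normal faithful semifinite trace $\tau$. An algebra is \emph{tracial} if $\tau$ is a state. A \emph{partition of unity} is a finite family of orthogonal projections with sum $1$. In index ranges, $[a,b)$ denotes an interval of integers. We write $\pm x\le D$ for $-D\le x\le D$, and $p'$ for the conjugate exponent of $p$.

The norm of $(x_i)$ in $L_p(\M;\ell_\infty)$ is the infimum of $\|a\|_{2p}\sup_i\|y_i\|_\infty\|b\|_{2p}$ over all factorizations $x_i=ay_ib$. For self-adjoint $x_i$,
\begin{equation}\label{eq:order}
\|(x_i)\|_{L_p(\M;\ell_\infty)}=\inf\{\|D\|_p:\ \pm x_i\le D\text{ for all }i\}.
\end{equation}
Indeed, a factorization with $\|y_i\|_\infty\le1$ gives $D=(aa^*+b^*b)/2$, and $\pm x_i\le D$ gives $x_i=D^{1/2}y_iD^{1/2}$ with $\|y_i\|_\infty\le 1$. Since $t^{1/p}$ is operator monotone, we also have
\begin{equation}\label{eq:lp}
\pm x_i\le D:=\Big(\sum_j|x_j|^p\Big)^{1/p},\qquad \|D\|_p^p=\sum_j\|x_j\|_p^p .
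\end{equation}
We shall use the standard inequality
\begin{equation}\label{eq:super}
\sum_i\|g_i\|_q^q\le\Big\|\sum_i g_i\Big\|_q^q,\qquad g_i\in L_q(\M)_+,\quad 1\le q<\infty .
\end{equation}

The following facts can be found in \cite[Sections 2 and 6]{JX}. The spaces $L_p(\M;\ell_\infty)$, $1\le p\le\infty$, form a complex interpolation scale, and the norm of a family is the supremum of the norms of its finite subfamilies. For $1<p<\infty$ and a finite family, the norm is equivalent, with absolute constants, to
\begin{equation}\label{eq:dual}
\sup\Big\{\Big|\sum_i\tau(g_ix_i)\Big|:\ g_i\ge0,\ \Big\|\sum_i g_i\Big\|_{p'}\le1\Big\}.
\end{equation}
The space $L_p(\M;c_0)$ is the closure in $L_p(\M;\ell_\infty)$ of the finitely supported sequences, and its elements tend to $0$ b.a.u. Here $x_n\to x$ b.a.u.\ means that there are projections $e$ with $\tau(1-e)$ arbitrarily small and $\|e(x_n-x)e\|_\infty\to0$.

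\subsection{Ces\`aro averages}
Write $M_n(T)=\frac1n\sum_{m=0}^{n-1}T^m$, and let $E_T$ be the mean ergodic projection of $T$.

\begin{thm}[{\cite[Theorem 1.1]{GHR}}]\label{thm:akc}
For $1<p<\infty$ there is a constant $C_p$ such that $\|(M_n(T)x)_n\|_{L_p(\M;\ell_\infty)}\le C_p\|x\|_p$ for every semifinite $\M$, every positive contraction $T$ of $L_p(\M)$ and every $x\in L_p(\M)$.
\end{thm}

We apply this only to powers of the operator $T$ in Theorem \ref{main}(i). For automorphisms and Dunford--Schwartz operators \cite{JX} is therefore enough, and for limits of convex combinations of positive Lamperti contractions \cite{HRW} is enough.

\begin{lem}\label{lem:flat}
Let $T$ be as in Theorem \ref{thm:akc}. Let $w(0)\ge w(1)\ge\cdots>0$, and suppose that $V_Q=\sum_{m<Q}w(m)$ tends to infinity. Then
\[
\Big(\frac1{V_Q}\sum_{m<Q}w(m)T^mx-E_Tx\Big)_{Q\ge1}
\]
belongs to $L_p(\M;c_0)$ and has norm at most $(C_p+1)\|x\|_p$.
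\end{lem}

\begin{proof}
First let $w=1$. The sequence vanishes if $Tx=x$. If $x=y-Ty$, it equals $((y-T^Qy)/Q)_Q$, which lies in $L_p(\M;c_0)$ by \eqref{eq:lp}. Such elements span a dense subspace, so Theorem \ref{thm:akc} gives the claim. In general, summation by parts writes the weighted average as a convex combination $\sum_{n\le Q}\lambda_{Q,n}M_n(T)x$, where $\lambda_{Q,n}\to0$ for each fixed $n$. Such a matrix acts contractively on $L_p(\M;c_0)$.
\end{proof}

\subsection{Embeddable algebras}
A tracial algebra is \emph{embeddable} if each of its countably generated subalgebras has a trace preserving embedding into an ultrapower of the hyperfinite $\mathrm{II}_1$ factor. This class is closed under corners, tracial ultraproducts and finite or infinite tensor products. A semifinite algebra $\M$ is \emph{embeddable} if $e\M e$, with its normalized trace, is embeddable whenever $0<\tau(e)<\infty$.

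We need two classical results.

\begin{thm}[{Kirchberg \cite[Proposition 4.6]{Ki}; see also \cite[Section 1]{DJ}}]\label{thm:kir}
Let $\N$ be tracial. Suppose that for all unitaries $u_1,\dots,u_n\in\N$ and all $\delta>0$ there are unitary matrices $v_1,\dots,v_n$ with $|\tau(u_i^*u_j)-\operatorname{tr}(v_i^*v_j)|<\delta$ for all $i,j$, where $\operatorname{tr}$ is the normalized trace. Then $\N$ is embeddable.
\end{thm}

For $g\in L_2(\M)_+$ and $t>0$ put $\widehat g(t)=\chi_{(\sqrt t,\infty)}(g)$. Then $\widehat g$ has norm $\|g\|_2$ in $L_2(\mathbb R_+;L_2(\M))$, and Connes' inequality \cite[Lemma 1.2.6]{Co} states that
\begin{equation}\label{eq:connes}
\|\widehat g-\widehat h\|^2\le\|g-h\|_2\,\|g+h\|_2,\qquad g,h\in L_2(\M)_+ .
\end{equation}

\section{Constraint systems and non-embeddable factors}\label{sec:sys}

In this section we replace the approximate statement that a factor is not embeddable by an exact one. We use the binary constraint systems of \cite{CM}.

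\begin{defn}
A \emph{constraint system} $\Gamma$ consists of a finite set $X$ of variables and a finite family of constraints $(X_y,A_y)_{y\in Y}$, where the sets $X_y$ cover $X$ and $\emptyset\ne A_y\subseteq\{0,1\}^{X_y}$. A \emph{solution} in a tracial algebra is a family of projections $(e_x)_{x\in X}$ such that, for each $y$, the projections $(e_x)_{x\in X_y}$ commute and have joint spectrum in $A_y$. We call $\Gamma$ \emph{obstructed} if it has no solution in any embeddable tracial algebra.
\end{defn}

A constraint can require that some variables commute, that they form a partition of unity, or that $g\le g'$. It can also introduce as a new variable any projection which is a function of commuting variables. We may use symmetries $2e-1$ in place of projections $e$.

\begin{thm}\label{thm:encode}
If a $\mathrm{II}_1$ factor $\N$ is not embeddable, then some obstructed constraint system has a solution in $\N\bar\otimes\N$.
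\end{thm}

We first construct systems which bound a trace and an angle.

\begin{lem}\label{lem:tests}
Let $d=2^m\ge4$, let $0\le j\le d$, and let $\mathcal Q$ be a $\mathrm{II}_1$ factor.
\begin{enumerate}[label=\emph{(\roman*)}]
\item There is a system with a distinguished variable $g$ such that $\tau(g)\le j/d$ in every solution, and every projection $g\in\mathcal Q$ with $\tau(g)\le j/d$ extends to a solution in $\mathcal Q$.
\item If $j\ge1$, there is a system with distinguished variables $g,g'$ such that $\|gg'\|_\infty^2\le j/d$ in every solution, and every pair of projections in $\mathcal Q$ with $\|gg'\|_\infty^2\le j/d$ and $\tau(g)+\tau(g')\le1/d$ extends to a solution in $\mathcal Q$.
\end{enumerate}
\end{lem}

\begin{proof}
Take symmetries $s_1,\dots,s_m,t_1,\dots,t_m$. For all $i\ne k$ we require that $s_i$ and $t_i$ commute with $s_k$ and $t_k$, that $s_is_k$ commutes with $t_it_k$, that $s_it_k$ commutes with $t_is_k$, and that
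\[
(s_is_k)(t_it_k)=-(s_it_k)(t_is_k).
\]
This is the Mermin--Peres square. The last relation reads $s_it_is_kt_k=-s_it_it_ks_k$, that is, $s_kt_k=-t_ks_k$. Hence every solution generates a unital copy of the matrix algebra $\mathbb M_d$. Conversely, the Pauli matrices in any such copy give a solution. Let $E_1,\dots,E_d$ and $F_1,\dots,F_d$ be the minimal joint spectral projections of the $s_i$ and of the $t_i$. They satisfy $\tau(E_a)=1/d$ and $E_aF_bE_a=E_a/d$.

For (i), add the constraint $g\le E_1+\dots+E_j$. Both assertions follow from the comparison of projections in a factor.

For (ii), put $E=E_1$, $F=F_1+\dots+F_j$ and $c=j/d$, and add the constraints $g\le E$ and $g'\le F$. Since $EFE=cE$, every solution has $\|gg'\|^2_\infty\le c$.

Conversely, let $g,g'\in\mathcal Q$ be as in the statement, and fix a unital copy of $\mathbb M_d$ in $\mathcal Q$. The element $w=c^{-1/2}FE$ satisfies $w^*w=E$, $Fw=w$ and $Ew=c^{1/2}E$. By the assumption on the traces, there are partial isometries $\alpha,\gamma$ with $\alpha^*\alpha=g$, $\gamma^*\gamma=g'$ and orthogonal ranges under $E$. Put
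\[
b=c^{-1/2}gg',\qquad \beta=w\big(\alpha b+\gamma(g'-b^*b)^{1/2}\big).
\]
Then $\beta^*\beta=g'$ and $\alpha^*\beta=gg'$. Hence $g\xi+g'\xi'\mapsto\alpha\xi+\beta\xi'$ defines a partial isometry in $\mathcal Q$. As $\mathcal Q$ is finite, it extends to a unitary $U\in\mathcal Q$. We have $g\le U^*EU$ and $g'\le U^*FU$, so the copy $U^*\mathbb M_dU$ gives a solution.
\end{proof}

\begin{lem}\label{lem:moment}
Let $e_0,f_0$ be projections in a $\mathrm{II}_1$ factor $\N$ and let $\delta>0$. There is a system with distinguished variables $e,f$ such that $\tau(ef)\le\tau(e_0f_0)+\delta$ in every solution, and which has a solution in $\N\bar\otimes\N$ with $e=e_0\otimes1$ and $f=f_0\otimes1$.
\end{lem}

\begin{proof}
Choose $d=2^m\ge\max(4,2/\delta)$. The positive contraction $c=(e_0+f_0-1)^2$ commutes with $e_0$ and $f_0$, and $ce_0=e_0f_0e_0$. For $1\le j\le d$ let $c_j$ be the spectral projection of $c$ for $((j-1)/d,j/d]$, with the point $0$ included when $j=1$. Put $\theta_j=\tau(e_0c_j)$.

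The system has a partition of unity $(r_{ji})$, $1\le j\le d$, $1\le i\le2d$, which commutes with $e$ and with $f$. Using Lemma \ref{lem:tests}, with separate auxiliary variables each time, we impose
\[
\|(er_{ji})(fr_{ji})\|_\infty^2\le\frac jd,\qquad
\tau\Big(e\sum_i r_{ji}\Big)\le\frac{\lceil d^2\theta_j\rceil}{d^2}.
\]
To solve the system in $\N\bar\otimes\N$, take $r_{ji}=c_j\otimes r_i$, where $(r_i)$ is a partition of unity with $\tau(r_i)=1/(2d)$. The conditions of Lemma \ref{lem:tests} are then met. On the other hand, in any solution,
\[
\tau(ef)=\sum_{j,i}\tau(er_{ji}\,fr_{ji})\le\sum_{j}\frac jd\Big(\theta_j+\frac1{d^2}\Big)\le\tau(ce_0)+\frac2d\le\tau(e_0f_0)+\delta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:encode}]
By Theorem \ref{thm:kir}, there are unitaries $u_1,\dots,u_n\in\N$ and $\delta>0$ such that no unitaries $v_i$ in an embeddable tracial algebra satisfy $|\tau(v_i^*v_j)-\tau(u_i^*u_j)|\le\delta$ for all $i,j$. After decreasing $\delta$, we may assume that $u_i=\sum_{a=1}^m\lambda_{ia}p_{ia}$, where $|\lambda_{ia}|=1$ and $(p_{ia})_a$ is a partition of unity.

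Consider the system whose variables include partitions of unity $(e_{ia})_a$, and in which Lemma \ref{lem:moment} is used to impose
\[
\tau(e_{ia}e_{jb})\le\tau(p_{ia}p_{jb})+\frac\delta{2m^2}\qquad(i\ne j,\ 1\le a,b\le m).
\]
It has a solution in $\N\bar\otimes\N$. In any solution, the differences $\tau(e_{ia}e_{jb})-\tau(p_{ia}p_{jb})$ have sum zero over $a,b$. Their absolute values therefore have sum at most $\delta$. Thus the unitaries $v_i=\sum_a\lambda_{ia}e_{ia}$ approximate the moments of the $u_i$ within $\delta$, and the system is obstructed.
\end{proof}

\section{Maximal inequalities associated with a constraint system}\label{sec:scheme}

We now pass from constraint systems to maximal operators on finite sets. It is convenient to work with the dual inequalities.

\begin{defn}
An \emph{averaging scheme} $\K$ consists of nonempty finite sets $Y$, $Z$ and $A_y$ $(y\in Y)$, a weight $\pi:Z\to(0,\infty)$, and probability vectors $K_{y,a}$ on $Z$ for $y\in Y$, $a\in A_y$. For $1<q<\infty$, let $\kappa_q(\K)$ be the least constant $\kappa$ such that
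\begin{equation}\label{eq:kappa}
\sum_z\pi(z)\|G_z\|_q^q\le\frac{\kappa^q}{|Y|}\sum_y\Big\|\sum_ag_{y,a}\Big\|_q^q,
\qquad G_z=\frac1{\pi(z)|Y|}\sum_{y,a}K_{y,a}(z)g_{y,a},
\end{equation}
for all embeddable $\M$ and all $g_{y,a}\in L_q(\M)_+$.

A \emph{model} of $\K$ in a tracial algebra consists of projections $(e_z)_{z\in Z}$ and partitions of unity $(e_{y,a})_{a\in A_y}$ such that
\[
\sum_z\pi(z)\tau(e_z)=1\qquad\text{and}\qquad e_{y,a}\le e_z\ \text{ whenever }K_{y,a}(z)>0 .
\]
\end{defn}

Inequality \eqref{eq:kappa} is dual to the maximal inequality, in the index $a$, for the averages $\sum_zK_{y,a}(z)F(z)$. A model gives a function $F(z)=e_z$ of norm $1$ whose averages admit no majorant of trace less than $1$.

\begin{prop}\label{prop:scheme}
Let $\Gamma$ be obstructed and let $\theta>0$. There are a scheme $\K$ and an integer $s$ such that:
\begin{enumerate}[label=\emph{(\roman*)}]
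\item $\kappa_q(\K)\le1$ for all $1<q<\infty$, and $\kappa_2(\K)\le\theta$;
\item if $\Gamma$ has a solution in $\N$, then $\K$ has a model in $\N^{\otimes s}$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the basic scheme.} Adding one variable, we may assume that some $x_0$ belongs to every $X_y$ and that $a_{x_0}=1$ for all $a\in A_y$. Choose $y\in Y$ uniformly and then $x\in X_y$ uniformly, and write $\E$ for the expectation. Let $Z=X\times\{0,1\}$, let $\pi(x,b)$ be the probability of $x$, and let $K_{y,a}$ be uniform on $\{(x,a_x):x\in X_y\}$. Call this scheme $\K_0$. A solution $(e_x)$ gives a model, with $e_{(x,1)}=e_x$, $e_{(x,0)}=1-e_x$ and $e_{y,a}=\prod_{x\in X_y}e_{(x,a_x)}$.

Given $(g_{y,a})$, put
\[
g_y=\sum_ag_{y,a},\qquad H_{y,x,b}=\sum_{a:\,a_x=b}g_{y,a}.
\]
Then $G_{x,b}=\E(H_{y,x,b}\mid x)$ and $H_{y,x,0}+H_{y,x,1}=g_y$. Jensen's inequality and \eqref{eq:super} give $\kappa_q(\K_0)\le1$.

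\emph{Step 2: $\kappa_2(\K_0)<1$.} For $q=2$ the defect in Step 1 is
\[
\E\|g_y\|_2^2-\sum_z\pi(z)\|G_z\|_2^2
=\E\Big(2\tau(H_{y,x,0}H_{y,x,1})+\sum_b\|H_{y,x,b}-G_{x,b}\|_2^2\Big).
\]
Suppose that $\kappa_2(\K_0)=1$. Then there is a sequence of embeddable algebras and of families with $\E\|g_y\|_2^2=1$ along which the defect tends to $0$. We suppress the index of the sequence. Two distinct elements of $A_y$ differ at some variable, so
\[
\tau(g_{y,a}g_{y,a'})\to0\quad(a\ne a'),\qquad \|H_{y,x,b}-G_{x,b}\|_2\to0\quad(x\in X_y).
\]
In particular, $\gamma=G_{x_0,1}$ satisfies $\|g_y-\gamma\|_2\to0$ for all $y$, and $\|\gamma\|_2\to1$.

We observe that $\|\widehat{g+h}-\widehat g-\widehat h\|\to0$ whenever $g,h\ge0$ are bounded in $L_2$ and $\tau(gh)\to0$. To see this, write $g=u_++r$ and $h=u_-+r$, where $u=g-h$. Then
\[
\tau(gh)=\|r\|_2^2+\tau(hu_+)+\tau(gu_-)\ge\|r\|_2^2 .
\]
Since $u_+$ and $u_-$ have orthogonal supports, $\widehat{u_++u_-}=\widehat{u_+}+\widehat{u_-}$, and the observation follows from \eqref{eq:connes}.

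By this observation and \eqref{eq:connes}, the function
\[
\Delta(t)=\sum_y\Big\|\sum_a\widehat{g_{y,a}}(t)-\widehat\gamma(t)\Big\|_2^2
+\sum_y\sum_{x\in X_y}\Big\|\sum_{a:\,a_x=1}\widehat{g_{y,a}}(t)-\widehat{G_{x,1}}(t)\Big\|_2^2
\]
has integral tending to $0$, whereas $\int_0^\infty\tau(\widehat\gamma(t))\,dt\to1$. We may therefore choose $t$, depending on the index, with $\widehat\gamma(t)\neq0$ and $\Delta(t)=o(\tau(\widehat\gamma(t)))$. Each projection occurring in $\Delta(t)$ then has trace $O(\tau(\widehat\gamma(t)))$, and so does their join $e$.

The tracial ultraproduct of the corners $e\M e$ is embeddable. It contains projections $r\ne0$, $p_{y,a}$ and $p_x$ with
\[
\sum_ap_{y,a}=r,\qquad\sum_{a:\,a_x=1}p_{y,a}=p_x\quad(x\in X_y).
\]
Projections whose sum is a projection are orthogonal. Hence $(p_x)$ solves $\Gamma$ in the corner of $r$, which is a contradiction.

\emph{Step 3: products.} The product of two schemes $\K,\K'$ is formed from $Y\times Y'$, $Z\times Z'$, $A_y\times A'_{y'}$, $\pi\otimes\pi'$ and $K_{y,a}\otimes K'_{y',a'}$. The tensor product of two models is a model. Moreover
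\[
\kappa_q(\K\times\K')\le\kappa_q(\K)\,\kappa_q(\K').
\]
Indeed, given $(g_{y,y',a,a'})$, first apply \eqref{eq:kappa} for $\K'$, for each $z$, to the family
\[
\Big(\frac1{\pi(z)|Y|}\sum_{y,a}K_{y,a}(z)g_{y,y',a,a'}\Big)_{y',a'} .
\]
Then apply \eqref{eq:kappa} for $\K$, for each $y'$, to $(\sum_{a'}g_{y,y',a,a'})_{y,a}$. It remains to take for $\K$ the $s$-th power of $\K_0$ with $s$ large.
\end{proof}

\section{Transference to the integers}\label{sec:int}

In this section we realize a scheme by translation invariant averages.

\subsection{Two inequalities for positive operators}
The first lemma is a form of the noncommutative Rosenthal inequality \cite{JX2}. We include its short proof.

\begin{lem}\label{lem:ros}
Let $2\le q<\infty$, and let $\xi_\ell$ be finitely many independent random elements of $L_q(\M)_+$ on a finite probability space. Put $\xi=\sum_\ell\xi_\ell$ and $d=(\sum_\ell\E\|\xi_\ell\|_q^q)^{1/q}$. If $\|\E\xi\|_q\le1$, then
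\[
(\E\|\xi-\E\xi\|_q^q)^{1/q}\le c_q(d+\sqrt d),
\]
where $c_q$ depends only on $q$.
\end{lem}

\begin{proof}
Denote the left side by $t$. In this proof norms include the integration over the probability space. Symmetrization and the noncommutative Khintchine inequality \cite{LP} give $t^2\le c^2\|\sum_\ell\xi_\ell^2\|_{q/2}$ with $c=c(q)$. Write $\sum_\ell\xi_\ell^2$ as the product of the row $(\xi_\ell^{1/2})$, the diagonal matrix $(\xi_\ell)$ and the column $(\xi_\ell^{1/2})$. H\"older's inequality bounds its norm by $\|\xi\|_q\,d\le(1+t)d$. Hence $t^2\le c^2d(1+t)$, and so $t\le c^2d+c\sqrt d$.
\end{proof}

The second lemma says that a random partition which rarely joins two given indices nearly preserves the $\ell_q$-norm. It is essential that the error term is controlled by $\|\sum_h g_h\|_q$, whatever the number of indices.

\begin{lem}\label{lem:hash}
Let $2\le q<\infty$, and let $(g_h)_{h\in H}$ be a finite family in $L_q(\M)_+$ with sum $g$. Let $\Pi$ be a random partition of $H$ in which any two distinct indices lie in the same class with probability at most $\delta$. Then
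\[
\Big(\E\sum_{C\in\Pi}\Big\|\sum_{h\in C}g_h\Big\|_q^q\Big)^{1/q}
\le\Big(\sum_h\|g_h\|_q^q\Big)^{1/q}+2\delta^{1/q}\|g\|_q .
\]
\end{lem}

\begin{proof}
Write $g_h^{1/2}=b_hg^{1/2}$ with $b_h\in\M$ and $\sum_hb_h^*b_h\le1$. If $V$ is the column $(b_hg^{1/2})_{h\in C}$, then $V^*V=\sum_{h\in C}g_h$ and $VV^*=[b_hgb_{h'}^*]_{h,h'\in C}$. The left side of the inequality is therefore the $L_q$-norm of the random matrix
\[
[1_{h\sim h'}\,b_hgb_{h'}^*]_{h,h'\in H},
\]
where $h\sim h'$ means that $h$ and $h'$ lie in the same class. The diagonal of this matrix is $(g_h)$. Its off-diagonal part is $\Theta(g)$, where $\Theta$ is the linear map
\[
\Theta(x)=[1_{h\sim h',\,h\ne h'}\,b_hxb_{h'}^*]_{h,h'\in H}.
\]
The map $x\mapsto[b_hxb_{h'}^*]$ is contractive on $L_\infty$ and on $L_2$. Since $\Theta(x)$ is a difference of two block diagonal parts of this matrix, $\Theta$ has norm at most $2$ on $L_\infty$. On $L_2$ we have
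\[
\E\|\Theta(x)\|_2^2\le\delta\sum_{h,h'}\|b_hxb_{h'}^*\|_2^2\le\delta\|x\|_2^2 .
\]
By interpolation, $\Theta$ has norm at most $2\delta^{1/q}$ on $L_q$.
\end{proof}

\subsection{Weights built from prime divisors}\label{ss:primes}
Fix a scheme $\K$, a number $0<\eps<1$ and an even integer $q_0\ge2$. Identify $Y$ with $\Z/|Y|\Z$, and write $\bar v\in Y$ for the class of an integer $v$. Let $W$ be a large integer. The symbols $O$ and $o$ refer to $W\to\infty$. They may depend on $\K,\eps,q_0$, but never on the algebra or on the operators involved.

Choose an integer $c$ with $\log c>\sum_z\pi(z)$. By Mertens' theorem, the sum of $1/\ell$ over the primes $\ell\in(W,W^c]$ tends to $\log c$. For large $W$ we can thus choose disjoint sets $\mathcal P_z$ of such primes with
\[
\frac{\eps\pi(z)}2\le\beta_z:=\sum_{\ell\in\mathcal P_z}\frac1\ell\le\eps\pi(z),\qquad z\in Z .
\]
Put $P=W^{2cq_0+1}$ and $I=\{(v,a):v\in[0,P),\ a\in A_{\bar v}\}$. For $m\in\Z$ and $(v,a)\in I$, define
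\[
\psi_z(m)=\frac1{\beta_z}\,\#\{\ell\in\mathcal P_z:\ \ell\mid m\},\qquad
\phi_{v,a}(m)=\sum_zK_{\bar v,a}(z)\,\psi_z(m+v).
\]
These functions have mean value $1$. We compare them with the constant weight by means of the operator
\[
(\Lambda F)(t)=\Big(\frac1P\sum_{u\in[0,P)}(\phi_{v,a}(u+t)-1)F(u)\Big)_{(v,a)\in I},\qquad t\in[0,|Y|).
\]
Let $\|\Lambda\|_p$ be its norm from $L_p([0,P);L_p(\M))$ to $L_p([0,|Y|);L_p(\M;\ell_\infty))$, where both intervals carry the uniform probability. The average of $\psi_z$ over $P$ consecutive integers is at most $2$, so $\|\Lambda\|_\infty\le3$.

\begin{prop}\label{prop:arith}
Let $\M$ be embeddable, let $q\in\{2,q_0\}$ and write $\kappa=\kappa_q(\K)$. Then
\[
\|\Lambda\|_{q'}\le c'_q\big(\kappa/\eps+\sqrt{\kappa/\eps}\big)+o(1),
\]
where $c'_q$ depends only on $q$.
\end{prop}

\begin{proof}
Let $g_{t,v,a}\in L_q(\M)_+$, put $g_t=\sum_{v,a}g_{t,v,a}$, and assume that $|Y|^{-1}\sum_t\|g_t\|_q^q\le1$. Set
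\[
g=\frac1{|Y|}\sum_tg_t,\qquad \xi(u)=\frac1{|Y|}\sum_{t,v,a}\phi_{v,a}(u+t)\,g_{t,v,a}.
\]
Note that $\|g\|_q\le1$. By \eqref{eq:dual}, it suffices to bound $(P^{-1}\sum_{u\in[0,P)}\|\xi(u)-g\|_q^q)^{1/q}$.

\emph{Step 1: one copy of the scheme for each translate.} We group the terms according to $h=t+v\in[0,P+|Y|)$. For fixed $h$, the map $t\mapsto y=\overline{h-t}$ is a bijection from $[0,|Y|)$ onto $Y$. Put $g^h_{y,a}=g_{t,h-t,a}$, which is understood to be $0$ if $h-t\notin[0,P)$. Let $G^h_z$ be associated with $(g^h_{y,a})_{y,a}$ as in \eqref{eq:kappa}. Then $\sum_{z,h}\pi(z)G^h_z=g$. By \eqref{eq:kappa} and \eqref{eq:super},
\begin{equation}\label{eq:game}
\sum_z\pi(z)\sum_h\|G_z^h\|_q^q\le\frac{\kappa^q}{|Y|}\sum_t\sum_h\Big\|\sum_ag_{t,h-t,a}\Big\|_q^q\le\kappa^q .
\end{equation}
Moreover $\xi(u)=\sum_\ell\xi_\ell(u)$, where for $\ell\in\mathcal P_z$
\[
\xi_\ell(u)=\frac{\pi(z)}{\beta_z}\sum_{h:\ \ell\mid u+h}G_z^h .
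\]
In particular $0\le\xi_\ell(u)\le g/\beta_z$.

\emph{Step 2: the estimate over a full period.} Let $u$ be uniform modulo the product of all the chosen primes. By the Chinese remainder theorem the $\xi_\ell$ are independent, and $\E\xi=g$. With $d$ as in Lemma \ref{lem:ros},
\[
d^q=\sum_z\pi(z)\Big(\frac{\pi(z)}{\beta_z}\Big)^{q-1}\sum_{\ell\in\mathcal P_z}\frac1{\ell\beta_z}\sum_{r\bmod\ell}\Big\|\sum_{h\equiv r\ (\ell)}G_z^h\Big\|_q^q .
\]
For fixed $z$, choose $\ell\in\mathcal P_z$ with probability $1/(\ell\beta_z)$, and partition the indices $h$ into residue classes modulo $\ell$. A nonzero difference $h-h'$ has absolute value less than $2P$, so it has at most $2cq_0+2$ prime divisors greater than $W$. Thus Lemma \ref{lem:hash} applies with $\delta=O(1/W)$. We have $\|\sum_hG^h_z\|_q\le1/\pi(z)$ and $\pi(z)/\beta_z\le2/\eps$. Hence Minkowski's inequality and \eqref{eq:game} give
\[
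d\le2\kappa/\eps+o(1).
\]
Lemma \ref{lem:ros} now yields the required bound for $(\E\|\xi-g\|_q^q)^{1/q}$.

\emph{Step 3: passage to the interval $[0,P)$.} Since $q$ is even,
\[
\|\xi(u)-g\|_q^q=\sum_{\ell_1,\dots,\ell_q}\tau\Big(\prod_{i=1}^q(\xi_{\ell_i}(u)-\E\xi_{\ell_i})\Big).
\]
There are at most $W^{cq}$ terms. Each is $O(1)$ by H\"older's inequality, and is periodic in $u$ with period at most $W^{cq}$. The average over $[0,P)$ therefore differs from $\E\|\xi-g\|_q^q$ by $O(W^{2cq}/P)=o(1)$.
\end{proof}

\subsection{From weights to sets}
We can now construct the building blocks of our sequence. For $k\ge1$, let $\Delta_k$ be the real interval $[1+1/k,\,k+1]$.

\begin{prop}\label{prop:block}
Let $\Gamma$ be obstructed, let $k\ge1$ and let $\rho_0>0$. There are a number $0<\rho\le\rho_0$, an integer $L$ and a finite family $(R_i)_{i\in I}$ of nonempty subsets of $[0,L)$ with the following properties.
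\begin{enumerate}[label=\emph{(\roman*)}]
\item Let $\M$ be embeddable, let $p\in\Delta_k$, and let $T$ be a positive contraction of $L_p(\M)$. For each $x\in L_p(\M)_+$ there is $D$ with $\|D\|_p\le2^{-k}\|x\|_p$ and
\[
\pm\,T^L\Big(\frac1{\rho L}\sum_{r\in R_i}T^r-M_L(T)\Big)x\le D\qquad\text{for all }i\in I .
\]
\item Suppose that $\Gamma$ has a solution in $\N$. Then a finite tensor power of $\N$ contains an $L$-periodic sequence of projections $(F(u))_{u\in\Z}$, and partitions of unity $(e_i(u))_{i\in I}$ for $u\in\Z$, such that
\[
\frac1L\sum_{u\in[0,L)}\tau(F(u))\le2^{-k},\qquad e_i(u)\le F(u+r)\quad\text{for all }r\in R_i .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Put $\eta=2^{-k}$ and $\eps=\eta/3$, and fix an even $q_0>k+1$. We apply Subsection \ref{ss:primes} to a scheme given by Proposition \ref{prop:scheme}. By Proposition \ref{prop:arith}, once $W$ is large, $\|\Lambda\|_{q_0'}$ and $\|\Lambda\|_\infty$ are bounded by a constant depending only on $k$. On the other hand, $\|\Lambda\|_2$ is as small as we wish if we take first $\theta$ small and then $W$ large. Since $\Delta_k$ is a compact subinterval of $(q_0',\infty)$, interpolation lets us arrange that
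\[
\|\Lambda\|_p\le\eta/4\qquad\text{for all }p\in\Delta_k\text{ and all embeddable }\M .
\]

\emph{Step 1: weighted averages of $T$.} Let $\|x\|_p=1$, $x\ge0$, and apply $\Lambda$ to the function $u\mapsto T^ux$, which has norm at most $1$. For some $t\in[0,|Y|)$ the value at $t$ has maximal norm at most $\eta/4$. Use \eqref{eq:order} and apply the positive contraction $T^t$. This gives $D_0$ with $\|D_0\|_p\le\eta/3$ and
\[
\pm\frac1P\sum_{m\in[t,P+t)}(\phi_{v,a}(m)-1)T^mx\le D_0\qquad\text{for all }(v,a)\in I .
\]
Replacing $[t,P+t)$ by $[0,P)$ changes at most $2|Y|$ terms, whose positions do not depend on $(v,a)$, and $\phi_{v,a}=O(W^c)$. So for large $W$ there is $D_1$ with $\|D_1\|_p\le\eta/2$ and
\begin{equation}\label{eq:weights}
\pm\frac1P\sum_{m\in[0,P)}(\phi_{v,a}(m)-1)T^mx\le D_1\qquad\text{for all }(v,a)\in I .
\end{equation}
From now on $W$ is fixed.

\emph{Step 2: rounding.} Choose $0<\rho\le\rho_0$ so that $\rho\phi_{v,a}\le1$ for all $(v,a)$, and let $J$ be a large integer. For each $\lambda\in[0,1]$ there is a set $U_\lambda\subseteq[0,J)$, with $U_0=\emptyset$, such that the polynomial
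\[
c_\lambda(\zeta)=\frac1J\sum_{j\in[0,J)}(1_{U_\lambda}(j)-\lambda)\zeta^j
\]
is at most $C\sqrt{(\log J)/J}$ in modulus on the unit circle, with $C$ absolute. Indeed, include each point independently with probability $\lambda$, and apply Hoeffding's inequality at $J^2$ equally spaced points of the circle.

Let $\mathsf S$ be the shift on $\ell_p(\Z;L_p(\M))$. Then $c_\lambda(\mathsf S)$ has norm at most $1$ for $p=1,\infty$, and at most $C\sqrt{(\log J)/J}$ for $p=2$. By interpolation its norm tends to $0$ as $J\to\infty$, uniformly in $\lambda$, $\M$ and $p\in\Delta_k$. For any contraction $T_0$ of $L_p(\M)$ we have
\begin{equation}\label{eq:onesided}
\|T_0^Jc_\lambda(T_0)x\|_p\le2\|c_\lambda(\mathsf S)\|\,\|x\|_p .
\end{equation}
To see this, apply $c_\lambda(\mathsf S)$ to the sequence $j\mapsto1_{[0,2J)}(j)T_0^jx$. At each $j\in[0,J)$ the result is $T_0^jc_\lambda(T_0)x$, whose norm is at least the left side of \eqref{eq:onesided}.

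Put $L=PJ$. For $i=(v,a)\in I$ define
\[
R_i=\{m+Pj:\ m\in[0,P),\ j\in U_{\rho\phi_i(m)}\}.
\]
Then
\[
\frac1{\rho L}\sum_{r\in R_i}T^r-M_L(T)
=M_J(T^P)\,\frac1P\sum_{m\in[0,P)}(\phi_i(m)-1)T^m
+\frac1{\rho P}\sum_{m\in[0,P)}T^mc_{\rho\phi_i(m)}(T^P).
\]
Apply this to $T^Lx$. By \eqref{eq:weights}, the first term lies between $\pm T^LM_J(T^P)D_1$. By \eqref{eq:onesided} with $T_0=T^P$, the second term has norm at most $\eta/(2|I|)$ if $J$ is large. Adding the absolute values of these $|I|$ self-adjoint elements to $T^LM_J(T^P)D_1$, we obtain (i). The case $\M=\mathbb C$, $T=1$ shows that the sets $R_i$ are nonempty.

\emph{Step 3: proof of \emph{(ii)}.} Take a model $(e_z)$, $(e_{y,a})$ of $\K$ in a tensor power of $\N$. For $u\in[0,P)$, put
\[
F(u)=\bigvee\{e_z:\ \psi_z(u)>0\text{ or }\psi_z(u+P)>0\},
\]
and extend $F$ with period $P$. At most $3P/\ell$ integers in $[0,2P)$ are multiples of a chosen prime $\ell$. Hence
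\[
\frac1P\sum_{u\in[0,P)}\tau(F(u))\le3\sum_z\beta_z\tau(e_z)\le3\eps=\eta .
\]
Let $e_{v,a}(u)=e_{\bar v,a}$ if $u\equiv v\pmod P$, and $e_{v,a}(u)=0$ otherwise. For each $u$ this is a partition of unity. If $r=m+Pj\in R_{v,a}$, then $\phi_{v,a}(m)>0$. So there is $z$ with $K_{\bar v,a}(z)>0$ and $\psi_z(m+v)>0$. Since $m+v\in[0,2P)$, we conclude that
\[
e_{\bar v,a}\le e_z\le F(v+m)=F(v+r).\qedhere
\]
\end{proof}

\section{Ergodic theorems along the sequence}\label{sec:erg}

\subsection{Construction of the sequence}
Up to relabelling there are only countably many constraint systems. List the obstructed ones as $\Gamma_1,\Gamma_2,\dots$ so that each occurs infinitely often. Apply Proposition \ref{prop:block} to $\Gamma_k$ and $k$, successively. We obtain numbers $1\ge\rho_1\ge\rho_2\ge\cdots$, integers $L_k$ and families $(R_i)_{i\in I_k}$.

We choose integers $0<Q_1<Q_2<\cdots$ and a set $S\subseteq[Q_1,\infty)$ of integers as follows. Both $Q_k$ and $Q_{k+1}$ are multiples of $L_k$, and $j_k=Q_k/L_k$ is so large that
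\begin{equation}\label{eq:tail}
\big\|(1/j)_{j\ge j_k}\big\|_{\ell_{1+1/k}}\le2^{-k}\rho_k .
\end{equation}
The interval $[Q_k,Q_{k+1})$ is divided into consecutive intervals $\Omega_i$, $i\in I_k$, whose endpoints are multiples of $L_k$, and
\[
S\cap\Omega_i=(R_i+L_k\Z)\cap\Omega_i .
\]
Let $N_i$ be the number of elements of $S$ up to the end of $\Omega_i$. We take each $\Omega_i$ so long that
\begin{equation}\label{eq:long}
|S\cap\Omega_i|\ge(1-2^{-k})N_i .
\end{equation}
The last of these intervals can be prolonged until $Q_{k+1}$ meets the requirements of the next stage. Finally, $(n_j)$ is the increasing enumeration of $S$.

\subsection{Embeddable algebras}

\begin{proof}[Proof of Theorem \ref{main}(i)]
We may assume that $x\ge0$ and $\|x\|_p=1$. Put $w(m)=\rho_k$ on $[Q_k,Q_{k+1})$ and $w(m)=\rho_1$ on $[0,Q_1)$, and let $V_Q=\sum_{m<Q}w(m)$. Since $w$ is non-increasing, $V_Q\ge\rho_kQ$ for $Q\le Q_{k+1}$. By \eqref{eq:tail}, $V_{Q_k}\ge\rho_kj_k\ge2^k$, so Lemma \ref{lem:flat} applies to $w$. It remains to estimate the partial sums of
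\[
y_m=(1_S(m)-w(m))T^mx .
\]

Choose $k_0$ with $p\in\Delta_{k_0}$. Fix $k\ge k_0$, write $L=L_k$ and $\rho=\rho_k$, and let $D$ be given by Proposition \ref{prop:block}(i). On each period $[jL,(j+1)L)$ contained in $[Q_k,Q_{k+1})$, the set $S$ is a translate of one of the $R_i$. Therefore
\[
\pm\sum_{m\in[jL,(j+1)L)}y_m\le\rho L\,T^{(j-1)L}D .
\]
Theorem \ref{thm:akc}, applied to $T^L$, gives $D'$ with $M_j(T^L)D\le D'$ for all $j$ and $\|D'\|_p\le2C_p2^{-k}$. By \eqref{eq:lp} and \eqref{eq:tail}, there is $D''$ with $\|D''\|_p\le2^{-k}$ and
\[
\frac1{\rho j}\,T^{jL}M_L(T)x\le D''\qquad\text{for all }j\ge j_k .
\]
Now let $Q_k\le Q\le Q_{k+1}$ and $j=\lfloor Q/L\rfloor$. Separating the complete periods from the last incomplete one, we get
\[
\pm\sum_{m\in[Q_k,Q)}y_m\le\rho Lj\,M_j(T^L)D+L\,T^{jL}M_L(T)x\le\rho Lj\,(D'+D'')\le V_Q\,D_k,
\]
where $D_k=D'+D''$ has norm at most $(2C_p+1)2^{-k}$.

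Summing over the stages, we find that for all $Q\ge Q'\ge1$,
\[
\pm\frac1{V_Q}\sum_{m<Q}y_m\le\frac1{V_{Q'}}\sum_{m<Q_{k_0}}T^mx+\sum_{k\ge k_0}\min\Big(1,\frac{V_{Q_{k+1}}}{V_{Q'}}\Big)D_k .
\]
The norm of the right side is bounded by a constant depending only on $p$, and it tends to $0$ as $Q'\to\infty$. Together with \eqref{eq:order} and Lemma \ref{lem:flat}, this shows that
\[
\Big(\frac1{V_Q}\sum_{m\in S,\ m<Q}T^mx-E_Tx\Big)_{Q\ge1}\in L_p(\M;c_0),
\]
with norm bounded in terms of $p$. For $\M=\mathbb C$ and $T=1$ this says that $|S\cap[0,Q)|/V_Q\to1$. Taking $Q=n_N+1$, we conclude that $(B_N(T)x-E_Tx)_N$ belongs to $L_p(\M;c_0)$, again with norm bounded in terms of $p$. This gives both \eqref{eq:max} and the b.a.u.\ convergence.
\end{proof}

\subsection{Non-embeddable factors}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Write $\N=\mathbb M_2\otimes\N_0$. The factor $\N_0$ is not embeddable, so by Theorem \ref{thm:encode} some obstructed system $\Gamma$ has a solution in $\N_0\bar\otimes\N_0$. The algebra $\N^{\otimes\Z}$ contains $\mathcal A\bar\otimes\mathcal B$, where
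\[
\mathcal A=(\mathbb C^2)^{\otimes\Z},\qquad\mathcal B=\N_0^{\otimes\Z}.
\]
Both are invariant under $\sigma$. On $\mathcal A$ the automorphism $\sigma$ is the classical two-sided $2$-shift, and $\mathcal B$ contains every finite tensor power of $\N_0$.

Fix $k$ with $\Gamma_k=\Gamma$. Proposition \ref{prop:block}(ii) gives projections $F(u)$ and $e_i(u)$, $i\in I_k$, in $\mathcal B$. Let $H$ be a large multiple of $L_k$. By Rokhlin's lemma there is a projection $c\in\mathcal A$ such that the projections $\sigma^{-u}(c)$, $u\in[0,H)$, are orthogonal and $(H-Q_{k+1})\tau(c)\ge1-2^{-k}$. Define
\[
f_k=\sum_{u\in[0,H)}\sigma^{-u}(cF(u)),\qquad
e_i=\sum_{u\in[0,H-Q_{k+1})}\sigma^{-u}(c\,e_i(u)).
\]
Then $f_k$ is a projection with $\tau(f_k)\le2^{-k}$. The $e_i$ are orthogonal projections with $\sum_{i\in I_k}\tau(e_i)\ge1-2^{-k}$. If $m\in S\cap\Omega_i$, then $m<Q_{k+1}$ and $m\in R_i+L_k\Z$, so
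\[
\sigma^m(f_k)\ge\sum_{u\in[0,H-Q_{k+1})}\sigma^{-u}(cF(u+m))\ge e_i .
\]

Let $f$ be the join of the $f_k$ over all $k\ge k_1$ with $\Gamma_k=\Gamma$, where $k_1$ is so large that $\tau(f)<\eps$. For each of these infinitely many $k$, \eqref{eq:long} gives
\begin{equation}\label{eq:lower}
B_{N_i}(\sigma)f\ge(1-2^{-k})\,e_i\qquad\text{for all }i\in I_k .
\end{equation}
For any projection $e$ we have
\[
\tau(e)-2^{-k}\le\sum_{i\in I_k}\tau(e_iee_i)\le\sum_{i\in I_k}\|e_iee_i\|_\infty\,\tau(e_i)\le\max_{i\in I_k}\|ee_ie\|_\infty .
\]
Since $\min_{i\in I_k}N_i\to\infty$, this and \eqref{eq:lower} prove \eqref{eq:sweep}.

The shift is mixing: $\tau(\sigma^m(f)f)\to\tau(f)^2$ as $|m|\to\infty$. As the $n_j$ are distinct, it follows that $B_N(\sigma)f\to\tau(f)1$ in $L_2$. If $eB_N(\sigma)(f)e$ converges in operator norm, its limit must therefore be $\tau(f)e$, and then \eqref{eq:sweep} forces $\tau(e)\le\tau(f)$. This rules out b.a.u.\ convergence.

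Finally, suppose that $D\ge B_N(\sigma)f$ for all $N$. By \eqref{eq:lower},
\[
\tau(D)\ge\sum_{i\in I_k}\tau(e_iDe_i)\ge(1-2^{-k})^2
\]
for infinitely many $k$, so $\|D\|_p\ge1$. Since $\|f\|_p<\eps^{1/p}$ and $\eps$ is arbitrary, no maximal inequality holds for $p<\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cb}]
The first assertion is Theorem \ref{main}(i) for the shift on $\ell_\infty(\Z)\bar\otimes\mathbb M_d$.

By \cite{MIP} there is a non-embeddable $\mathrm{II}_1$ factor $\N$. Put $\mathcal Q=\N^{\otimes\Z}$, and suppose that the inequality holds on $\ell_p(\Z;L_p(\mathcal Q))$ with a constant $C$. Let $f\in\mathcal Q$ be a projection, fix $N_0$, and take $H>n_{N_0}$. Apply the inequality to $m\mapsto1_{[0,2H)}(m)\sigma^m(f)$. For $m\in[0,H)$ and $N\le N_0$, the $N$-th average at $m$ is $\sigma^mB_N(\sigma)f$. Hence
\[
\big\|(B_N(\sigma)f)_{N\le N_0}\big\|_{L_p(\mathcal Q;\ell_\infty)}\le2C\|f\|_p .
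\]
Letting $N_0\to\infty$, we contradict the last paragraph of the preceding proof.
\end{proof}

\begin{rem}
The sequence can be made almost as dense as the integers. Given any $\omega(j)\to\infty$, we may choose $Q_k$ so large that $\omega(j)\ge2/\rho_k$ whenever $j\ge\rho_kQ_k/2$. If $j$ is large and $n_j\in[Q_k,Q_{k+1})$, then $j\ge V_{n_j+1}/2\ge\rho_kn_j/2$. Hence $n_j\le j\,\omega(j)$ for all large $j$.
\end{rem}

\begin{rem}
Two questions remain open. First, the products in Proposition \ref{prop:scheme} require tensor powers of $\N$, which is why the Bernoulli shift appears. We do not know whether a non-embeddable factor must itself carry a positive contraction for which Theorem \ref{main}(i) fails. Second, we do not know whether the sequence can be chosen to be good also in $L_1$, for all automorphisms of embeddable algebras.
\end{rem}

\end{document}
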